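\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
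\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Holonomic supersingular representations]{Classifying the holonomic supersingular representations of $\mathrm{GL}_2(F)$ for $p>[F:\Q_p]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/\Q_p$ have degree $d$, with $1<d<p$. We consider the irreducible admissible supersingular mod $p$ representations of $\GL_2(F)$ that are defined over a finite field and have Gelfand--Kirillov dimension at most $d$. We prove that they are determined, up to an explicit finite ambiguity, by two-dimensional semisimple Galois representations. Every irreducible two-dimensional Galois representation corresponds to exactly one of them. The field may be ramified, and there is no genericity hypothesis.
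\end{abstract}

\maketitle

\section{Introduction}
\subsection{Supersingular representations}
Let $F/\Q_p$ be an extension of degree $d$ with absolute Galois group $G_F$, and put $G=\GL_2(F)$. After the work of Barthel and Livn\'e~\cite{BL}, the irreducible admissible mod $p$ representations of $G$ that remain to be understood are the supersingular ones. For $F=\Q_p$, Breuil~\cite{Br} matched them with the irreducible two-dimensional representations of $G_F$.

For larger fields there are too many of them. They occur in infinite families even when the $\GL_2(\cO_F)$-socle is required to consist of the Serre weights of one generic Galois representation. This was shown by Breuil and Pa\v{s}k\={u}nas~\cite{BP} for unramified $F$, and by Schein~\cite{Schein} for fields with residue field $\F_{p^2}$ and ramification degree at most $(p-1)/2$. Schein's families depend in addition on a Hamiltonian walk, and their $(\varphi,\Gamma)$-modules are in general not the expected ones. Moreover, no supersingular representation is finitely presented when $F\neq\Q_p$~\cite{Schraen,Wu}. One would therefore like a local condition that singles out the representations belonging to a Langlands correspondence, together with a classification of those that satisfy it.

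\subsection{Holonomic representations}
Put $K_n=1+p^nM_2(\cO_F)$. We call an admissible representation $\pi$ \emph{holonomic} if its Gelfand--Kirillov dimension is at most that of a principal series, that is, if
$$\dim\pi^{K_n}=O(p^{nd}).$$
For unramified $F$ and generic Galois representations, the Hecke eigenspaces in the mod $p$ cohomology of Shimura curves are holonomic~\cite{BHHMS1,HW}. For arbitrary $F$ and odd $p$, Sorgdrager~\cite{Sor} proved that the reduction of an admissible unitary Banach representation with an infinitesimal character is holonomic. The Casimir condition behind these bounds implies finite length~\cite{DLLM}, and it forces infinite-dimensional representations to have dimension exactly $d$~\cite{Zhao}. These results do not say what the irreducible holonomic representations are. As far as we know, for no $F\neq\Q_p$ has it been shown that there are only finitely many over a given finite field.

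\subsection{Results}
Let $\mathcal{S}$ be the set of isomorphism classes of irreducible admissible holonomic supersingular $\overline{\F}_p$-representations of $G$ that can be defined over a finite field. Let $D$ be the quaternion division algebra over $F$. Scholze~\cite{Sch} attaches to $\pi$ representations $\cJ^i(\pi)=H^i_{\text{\'et}}(\PP^1_{\mathbb{C}_p},\cF_\pi)$ of $D^\times\times G_F$. In Proposition~\ref{pro:CH} we extract from $\cJ^1(\pi)$, for $\pi\in\mathcal{S}$, a semisimple representation $\rho_\pi:G_F\to\GL_2(\overline{\F}_p)$. Its constituents are the irreducible $G_F$-subquotients of $\cJ^1(\pi)$, and its determinant encodes the central character of $\pi$. Our main theorem describes the fibres of $\pi\mapsto\rho_\pi$.

\begin{thm}\label{thm:intro}
Suppose that $1<d<p$. Let $\rho:G_F\to\GL_2(\overline{\F}_p)$ be continuous and semisimple, and put $\mathcal{S}(\rho)=\{\pi\in\mathcal{S}:\rho_\pi\simeq\rho\}$.
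\begin{enumerate}
\item If $\rho$ is irreducible, then $\mathcal{S}(\rho)$ has exactly one element.
\item If $\rho$ is a sum of two distinct characters, then $|\mathcal{S}(\rho)|\leq d-1$.
\item If $\rho$ is scalar, then $|\mathcal{S}(\rho)|$ is less than the number of partitions of $d$.
\end{enumerate}
\end{thm}

The proof says which representations can occur. Definition~\ref{def:list} gives a finite list $\mathcal{A}(\rho)$ of representations of $G_F\wr S_d$; for irreducible $\rho$ its only member is $\rho^{\otimes d}$. Each $A$ in the list defines a representation $\Pi(A)$ of the mirabolic subgroup. Every $\pi\in\mathcal{S}(\rho)$ is found inside some $\Pi(A)$, and each $A$ accounts for at most one $\pi$.

\begin{cor}\label{cor:finite}
If $1<d<p$, then over each finite field of characteristic $p$ the group $G$ has only finitely many absolutely irreducible admissible holonomic supersingular representations.
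\end{cor}

All the fields treated in~\cite{Schein} satisfy $d<p$.

\subsection{Overview of the proof}
A Fourier transform turns the restriction of $\pi$ to the mirabolic subgroup into a complex $W$ on the space $\Div^d$ of degree $d$ divisors on the Fargues--Fontaine curve. We regard $\pi$ as a sheaf on the semistable locus of the stack of rank two bundles. Then $W$ is obtained from $\pi$ by applying $d$ Hecke operators and one fixed functor.

Holonomicity is used only once: it shows that $\pi$ is not a quotient of any representation induced from the Borel subgroup. This allows us to extend morphisms across the unstable locus. We deduce that $W$ is constant, up to finite monodromy, as each of the $d$ points moves. Thus $W$ is generically given by a representation $A$ of $G_F\wr S_d$. The behaviour of $W$ when points collide shows that $A\neq0$ and restricts $A$ to our list. Finally, inverting the Fourier transform shows that $A$ determines $\pi$.

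Several ideas are borrowed from the geometric Langlands program. Whittaker sheaves on symmetric powers and their relation to Hecke operators go back to Drinfeld and Laumon~\cite{Dr,Lau}; see also~\cite{FGV}. Local constancy of Hecke operators is the subject of~\cite{NY}. The integration over the curve in Section~\ref{sec:monodromy} is one step of Beilinson's spectral projector~\cite{AGKRRV}, and non-vanishing of Whittaker coefficients was proved in characteristic zero in~\cite{FR}. The definition of $\rho_\pi$ is modelled on the excursion operators of V.~Lafforgue, as used in~\cite{FS}. For $F=\Q_p$ our Fourier transform is a form of Colmez's construction~\cite{Col}; an $\ell$-adic analogue is~\cite{AL}. Tensor powers of Galois representations were first related to $\Div^d$ in the mod $p$ setting in~\cite{BHHMS2}.

\subsection{Relation to the mod $p$ local Langlands correspondence}
For irreducible $\rho$, Theorem~\ref{thm:intro} characterizes a representation $\pi(\rho)$ in purely local terms. Section~\ref{sec:existence} shows that, up to normalization, it is the only irreducible holonomic subrepresentation of the space of mod $p$ quaternionic forms attached to a globalization of $\rho$. The question of locality, and its connection with multivariable $(\varphi,\cO_F^\times)$-modules, is discussed in~\cite{BHHKMSS}.

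For reducible $\rho$ we prove only upper bounds. The bound $d-1$ is the number of supersingular constituents predicted in~\cite{BP} in the generic unramified case. We do not expect the bound for scalar $\rho$ to be sharp when $d>2$.

\section{Preliminaries}
\subsection{Representations}
Let $\varpi$ be a uniformizer of $F$ and $q$ the cardinality of its residue field. Let $B\leq G$ be the upper triangular subgroup, $N\simeq F$ its unipotent radical, and $\overline N$ the opposite unipotent subgroup. Let $P$ be the group of matrices $\left(\begin{smallmatrix}a&n\\0&1\end{smallmatrix}\right)$.

\begin{asm}
From now on $1<d<p$. The field $k$ is finite of characteristic $p$, and is enlarged when convenient. The representation $\pi$ of $G$ over $k$ is absolutely irreducible, admissible, holonomic and supersingular, with central character $\zeta$.
\end{asm}

By~\cite[Theorem~1.1]{Pas}, the restriction $\pi|_B$ is absolutely irreducible, and $\Hom_B(\pi,\pi')=\Hom_G(\pi,\pi')$ for every smooth $\pi'$. In particular $\pi|_P$ is absolutely irreducible, and $\pi$ is determined by $\pi|_P$ and $\zeta$.

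\begin{lem}\label{lem:noind}
For every smooth $k$-representation $A$ of $B$, of any dimension, $\Hom_G(\Ind_B^GA,\pi)=0$.
\end{lem}
\begin{proof}
Let $\theta:\Ind_B^GA\to\pi$ be a $G$-map. The functions supported on $B\overline N$ form the space $C_c(\overline N,k)\otimes A$. Let $A_0$ be the set of $a$ with $\theta(C_c(\overline N,k)\otimes a)=0$. Since $\theta$ commutes with $\overline N$, this condition can be tested on an arbitrarily small neighbourhood of the base point of $B\backslash G$. Hence $A_0$ is $B$-stable and $\theta$ kills $\Ind_B^GA_0$. We may assume $A_0=0$.

Put $\overline N_1=\overline N\cap K_1$, and let $\mathbb{K}$ be the fraction field of $k[[\overline N_1]]=k[[Y_1,\dots,Y_d]]$. The matrix $g_n=\mathrm{diag}(1,1+p^n)$ acts by $Y_r\mapsto Y_r+(1+Y_r)Y_r^{p^n}$. We claim that an element $h\in\mathbb{K}$ fixed by $g_n$ for all large $n$ lies in $k$. If not, we may assume $dh\neq0$ after extracting $p$-th roots. Give the $Y_r$ distinct weights in $[1,2)$. Then
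$$g_nh-h=\sum_r\frac{\partial h}{\partial Y_r}(1+Y_r)Y_r^{p^n}+(\text{terms of weight}\geq2p^n-O(1)).$$
For large $n$ the non-zero summands have distinct weights, all smaller than that of the error. This proves the claim.

Let $A'\subseteq A$ be finite-dimensional and stable under $B\cap K_1$. Then $V=C(\overline N_1,A')$ is stable under $K_1$, and its dual is $k[[\overline N_1]]\otimes A'^\vee$. The $\mathbb{K}$-span of the image of $\pi^\vee$ is stable under $g_n$ for large $n$. By the claim it is defined over $k$, and since $A_0=0$ it is all of $\mathbb{K}\otimes A'^\vee$. Thus the dual of $V_0=\ker\theta|_V$ is a torsion $k[[\overline N_1]]$-module, and $\dim V_0^{K_n}=O(p^{n(d-1)})$. For large $n$ we obtain
$$\dim\pi^{K_n}\geq p^{(n-1)d}\dim A'-O(p^{n(d-1)}).$$
As $\pi$ is holonomic, $\dim A'$ is bounded. So $A$ is finite-dimensional, $N$ acts trivially on it, and $\Ind_B^GA$ has no supersingular constituent.
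\end{proof}

\subsection{Sheaves}
Fix an algebraically closed, spherically complete field $C$ of characteristic $p$, with value group $\mathbb{R}_{>0}$, containing $k$ and $\F_q$. Fix a pseudo-uniformizer $t$ and put $\Lambda=\cO_C/t$. All $\Lambda$-modules are almost modules; among these, $\Lambda$ is an injective cogenerator. All v-stacks lie over $*=\mathrm{Spa}\,C$. When working at a geometric point, we replace $C$ by a larger field of the same kind.

For a small v-stack $Z$, let $\cD(Z)$ be the category of discrete objects in Mann's category of solid almost $\cO_Z^+/t$-modules, and let $\one$ be its unit. We use the following facts.
\begin{enumerate}
\item[(S1)] The categories $\cD(Z)$ satisfy v-descent, and for totally disconnected $Z=\mathrm{Spa}(R,R^+)$ one gets the derived category of almost $R^+/t$-modules~\cite{Mann}. Pullbacks are $t$-exact, and vanishing can be tested at geometric points. A \emph{sheaf} is an object of the heart. Sheaves on $[*/H]$ are smooth representations of $H$ on $\Lambda$-modules. We write $V$ for the sheaf $V\otimes_k\one$.
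\item[(S2)] Partially proper maps of finite dimension, and their quotients by $p$-adic Lie groups, have functors $f_!$ that satisfy base change, the projection formula and excision~\cite{Mann,HM}. For proper maps $f_!=f_*$. For $[*/N]\to*$, the functor $f_!$ is the colimit of the $R\Gamma(\varpi^{-m}\cO_F,-)$ under corestriction.
\item[(S3)] Smooth rigid curves over untilts are cohomologically smooth, with dualizing complex $\one(1)[2]$~\cite{Mann}. By the primitive comparison theorem, $\PP^1$-bundles have their usual cohomology, generated by a Chern class, and $R\Gamma_c(\Aff^1,\one)=\Lambda(-1)[-2]$.
\item[(S4)] The space $X=\Div^1$ of degree one divisors on the Fargues--Fontaine curve of $F$ is proper and cohomologically smooth, with dualizing complex in degree $-2$; see~\cite[Theorem~4.5.1]{ALM} and its proof.
\end{enumerate}
If $f$ is proper and cohomologically smooth, then $f^*$ has a left adjoint $f_\natural$ that commutes with base change. It is right $t$-exact because $f^*$ is $t$-exact. For the geometry of the curve we refer to~\cite{FS}. A finite extension $F'/F$ gives a finite \'etale cover $X'\to X$, namely the space $\Div^1$ for $F'$.

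\begin{lem}\label{lem:liouville}
Let $S$ be a small v-stack, $\mathrm{pr}:X'\times S\to S$ the projection, and $Y\subseteq X'\times S$ the complement of finitely many sections.
\begin{enumerate}
\item If $\cV$ is a sheaf on $X'\times S$ and $\cM$ is a sheaf on $S$, then every map $\cV|_Y\to(\mathrm{pr}^*\cM)|_Y$ extends uniquely to $X'\times S$.
\item Pullback from $S$ to $Y$ is fully faithful on sheaves.
\end{enumerate}
\end{lem}
\begin{proof}
For a section $e$, the complex $e^!\mathrm{pr}^*\cM$ lies in degree $2$ by (S4). Removing the sections one at a time gives (1).

By (1) and base change, (2) reduces to the equality $H^0(X',M)=M$ for a $\Lambda$-module $M$. Now $X'$ is the quotient by $F'^\times$ of the punctured perfectoid open unit disc, on which a uniformizer acts by $Z\mapsto Z^{q'}$. On the circle $|Z|=|s|$, with $s\in C$, a section of $M$ is a finite sum $\sum_\alpha m_\alpha(s)(Z/s)^\alpha$, where $\alpha\in\Z[1/p]$. For an invariant section, $m_\alpha(s^{q'^n})=m_{\alpha q'^n}(s)$. If $\alpha\neq0$, this vanishes for large $|n|$. On the other hand $m_\alpha(s)=(s/s')^\alpha m_\alpha(s')$ whenever $|s/s'|^\alpha\leq1$. Taking $s'=s^{q'^n}$, with $n$ large and of the appropriate sign, gives $m_\alpha(s)=0$. So the section is constant.
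\end{proof}

\subsection{The Fourier transform}
Let $\BB_n$ be the Banach--Colmez space of sections of $\cO(n)$, and put $\BB=\BB_d$. Then $\Div^n=(\BB_n\setminus0)/F^\times$. The bundle $\cO(d)$ is the pullback of $\cO(1)$ from the curve for $\Q_p$, whose sections form the group $1+\cO^{\circ\circ}$. Hence $\BB=F\otimes_{\Q_p}(1+\cO^{\circ\circ})$ is a perfectoid open ball of dimension $d$, and the trace defines a character $\Psi:\BB\to1+\cO^{\circ\circ}$. Put $\psi_b(n)=\Psi(nb)$. The group $P$ acts on $\BB$ through $P/N=F^\times$, and the cocycle $\psi_b(n)$ defines an invertible sheaf $\psi$ on $[\BB/P]$. Define
$$\Phi:\cD([*/P])\to\cD([\BB/F^\times]),\qquad\Phi(V)=f_!(V\otimes\psi),$$
where $f:[\BB/P]\to[\BB/F^\times]$. By (S2), $\Phi$ has amplitude $[0,d]$.

A representation is \emph{$N$-trivial} if $N$ acts trivially on it. Since $N=pN$, such representations form a Serre subcategory.

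\begin{lem}\label{lem:fourier}
\begin{enumerate}
\item We have $R\Gamma_c(\BB,\one)=C_c(F,\Lambda)[-d]$. Multiplication by $\Psi(nb)$ acts as translation by $n$. Translation by $u\in\BB(C)$ acts as multiplication by $m\mapsto\Psi(mu)^{-1}$.
\item If $b\neq0$, then $R\Gamma_c([*/N],\psi_b)=0$.
\item The functor $\Phi$ is an equivalence. Up to a character of $P/N$, its inverse is $R\Gamma_c(\BB,-\otimes\psi^{-1})[d]$. A bounded complex has $N$-trivial cohomology if and only if its transform is supported at $0$.
\end{enumerate}
\end{lem}
\begin{proof}
By the K\"unneth formula, it suffices to prove (1) for the disc $1+\cO^{\circ\circ}$, with coordinate $1+Y$. The compactly supported cohomology of the open disc of radius $|r|$ is the fibre of the restriction from the closed disc to its boundary circle. It is therefore $\bigoplus_{\alpha<0}\Lambda(Y/r)^\alpha$, placed in degree $1$. The colimit as $|r|\to1$ is $\bigoplus_{\alpha<0}\Lambda Y^\alpha$. By Mahler's theorem, the map
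$$h\longmapsto\bigl(m\mapsto\mathrm{Res}\ h\,(1+Y)^m\,d\log(1+Y)\bigr)$$
identifies this module with $C_c(\Q_p,\Lambda)$. Here the residue is taken against $d\log(1+Y^{1/p^n})$ for any large $n$. The two formulas follow, since the form is invariant under translation.

The cohomology in (2) is killed by $\psi_b(n/p^m)-1=(\psi_b(n)-1)^{1/p^m}$ for all $n$ and $m$, so it is almost zero.

For (3), first ignore the action of $F^\times$. By (1), one composite of the two functors is convolution with the regular representation of $N$, which is the identity. By (2), the kernel of the other composite is supported on the diagonal of $\BB\times\BB$, where it is the invertible module $R\Gamma_c([*/N],\one)[d]$. This remains true after any base change, so it descends to the quotients by $F^\times$. The last assertion follows from (2) and the triviality of $\psi_0$.
\end{proof}

Put $w(V)=\Phi(V)|_{\Div^d}$. The \emph{Whittaker complex} of $\pi$ is $W=w(\pi)$. It is non-zero and lies in degrees $[0,d]$.

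\subsection{Hecke operators}\label{sec:hecke}
Let $\Bun$ be the stack of rank two bundles, $j$ the inclusion of its semistable locus, and $i$ the inclusion of the complement. The semistable locus is $[*/G]$ in even degrees and $[*/D^\times]$ in odd degrees. We place $\pi$ on the component of degree $0$. We write $j_*$ for the right adjoint of $j^*$ on the categories $\cD$.

For $x:S\to X$, let $H_x$ be the endofunctor of $\cD(\Bun\times S)$ for which $(H_x\cF)(E)$ is the cohomology of $\cF(E')$ over the $\PP^1$ of subsheaves $E'\subset E$ of colength one at $x$. Put
$$T_x=H_x[1],\qquad(Z_x\cF)(E)=\cF(E(-x))(-1).$$
By (S3), the left adjoint of $T_x$ is $T_x^L=Z_x^{-1}T_x$. We omit $x$ when it is the identity of $X$.

The dependence of $E(-x)$ on $x$ is through the Lubin--Tate torsor $X\to[*/F^\times]$, where $F^\times$ acts on bundles by scalars. If scalars act on $\cF$ by $\zeta$, then $Z_x\cF$ therefore varies with $x$ by the character
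$$\delta=\zeta^{\pm1}\omega^{-1}$$
of $G_F$. Here $\omega$ is the cyclotomic character, and the sign depends only on the normalization of class field theory. In particular, $\delta$ determines $\zeta$.

Over $\Bun\times X^2$, consider the stack of inclusions $E''\subset E$ whose determinant has divisor $x+y$. It has two resolutions $\nu_1$ and $\nu_2$. They classify flags $E''\subset E'\subset E$ with $E'/E''$ supported at $x$ and at $y$, respectively. Both are $\PP^1$-bundles over the locus $\mathcal{Z}=\{x=y,\ E''=E(-x)\}$ and isomorphisms elsewhere. The kernels $\cK_r=\nu_{r*}\one$ define $H_yH_x$ and $H_xH_y$, and they lie in triangles
\begin{equation}\label{equ:kernel}
\one\to\cK_r\to\one_{\mathcal{Z}}(-1)[-2].
\end{equation}
For $x=y$, the second arrow induces the counit $T_xT_x\to Z_x$, since both are given by restriction to the exceptional $\PP^1$ followed by the trace.

\begin{lem}\label{lem:swap}
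There is an isomorphism $s:\cK_1\to\cK_2$ compatible with the maps from $\one$. Over $x=y$, where $\cK_1=\cK_2$, it acts by $-1$ on the cohomology sheaf of degree $2$.
\end{lem}
\begin{proof}
The source of $\nu_2$ and the substack $\nu_2^{-1}(\mathcal{Z})$ are cohomologically smooth over $\Bun$, of dimensions $4$ and $2$. Hence the cohomology of $\cK_2$ with support in $\mathcal{Z}$ begins in degree $4$, and $\one\to\cK_2$ extends uniquely to $\cK_1$. By symmetry the extension is an isomorphism.

Let $h_r$ be the Chern class, on the source of $\nu_r$, of the graded piece of the flag that lies at $x$. The class $s(h_1)-h_2$ vanishes over $x\neq y$, so it lifts to cohomology with support over the diagonal. By smoothness, the map that forgets this support is pulled back from $X^2$. At a geometric point of the diagonal it is a map $\Lambda[-2]\to\Lambda$, hence zero. So $s(h_1)=h_2$ on the fibre over such a point. There $h_1=c_1(E'/E'')$ and $h_2=c_1(E/E')$, and these have degrees $-1$ and $1$ on the exceptional curve.
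\end{proof}

For a divisor $\dd=x_1+\dots+x_n$ over a geometric point, let $H_\dd$ be the Hecke operator defined by the proper space $\Gr_\dd$ of all $E'\subset E$ whose determinant has divisor $\dd$.

\begin{lem}\label{lem:split}
If $n<p$, then $H_\dd\to H_{x_n}\cdots H_{x_1}$ has a functorial retraction.
\end{lem}
\begin{proof}
We must split $\one\to\nu_*\one$, where $\nu$ is the resolution of $\Gr_\dd$ by full flags. By the K\"unneth formula we may assume $\dd=nx$. Put $R=B_{\mathrm{dR},x}^+$, with uniformizer $\xi$. Then $\Gr_\dd$ is the space of lattices $\Xi_n\subset\Xi_0=R^2$ of colength $n$. By induction it suffices to split $\one\to\mu_*\one$, where $\mu$ forgets $\Xi_{n-1}$ from a partial flag $\Xi_n\subset\Xi_{n-1}\subset\Xi_0$. The map $\mu$ is an isomorphism over the open set $\Gr^\circ$ where $\Xi_0/\Xi_n$ is cyclic, and a $\PP^1$-bundle over its complement $\Gr'$.

The closed subspaces $\{\Xi_n\subseteq\xi^mR\oplus R\}$ filter $\Gr_\dd$. The strata are the $R/\xi^{n-m}$, which are iterated $\Aff^1$-torsors. Hence there is a class $c\in H^2(\Gr_\dd,\one(1))$ of degree one on $\ell=\{\Xi_n\subset\xi^{n-1}R\oplus R\}\simeq\PP^1$.

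Write $\nu^*c=\sum a_rh_r$, where $h_r=c_1(\Xi_{r-1}/\Xi_r)$. A curve on which only $\Xi_r$ moves, with $\Xi_{r+1}=\xi\Xi_{r-1}$, is contracted by $\nu$. The classes $h_r$ and $h_{r+1}$ have degrees $1$ and $-1$ on it, so $a_r=a_{r+1}$. The line $\ell$ lifts to a curve on which only $\Xi_n$ moves, so $a_n=1$. Over $\Gr^\circ$, multiplication by $\xi$ identifies all the graded pieces, and thus $c=nh_n$ there. The class $h_n-c/n$ therefore gives a map $\one_{\Gr'}(-1)[-2]\to\mu_*\one$ which is an isomorphism on $H^2$. This splits $\mu_*\one$.
\end{proof}

\section{The Galois parameter}
\subsection{Extending morphisms}
The subsheaves of colength one of $\cO(1/2)$ are all trivial, and their trivializations form the Lubin--Tate tower over $\PP^1$. By~\cite[Theorems~1.1 and~3.2]{Sch}, the groups $\cJ^m(\pi)$ are smooth representations of $D^\times\times G_F$. They do not depend on the algebraically closed base field, and after tensoring with $\cO^+/p$ they almost compute the cohomology of $\cF_\pi\otimes\cO^+/p$. By d\'evissage the same holds modulo any $t$. Thus the $m$-th cohomology sheaf of $j^*Hj_!\pi$, on $[*/D^\times]\times X$, is the sheaf attached to $\cJ^m(\pi)$. Put $\tau=\cJ^1(\pi)$.

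\begin{lem}\label{lem:exact}
We have $j^*Tj_!\pi=\tau$ and $Tj_!\pi\in\cD^{\leq0}(\Bun\times X)$.
\end{lem}
\begin{proof}
We have $\cJ^0(\pi)=0$ by~\cite[Proposition~4.7]{Sch}. By duality, a non-zero linear form on $\cJ^2(\pi)$ would give compatible non-zero maps $\cF_\pi\to\cO^+/t^n$ for all $n$. Their limit is a $G$-equivariant map from $\pi$ to the characteristic $p$ functions on the Lubin--Tate tower. A function $h$ in the image comes from a finite level, which is a smooth rigid curve. There $h^\sharp$ is an analytic function with roots of all $p$-power orders, so $h$ is locally constant. But $\SL_2(F)$ acts trivially on the components of the tower~\cite{Str}. Hence $\cJ^2(\pi)=0$.

The only other bundle in the support of $Tj_!\pi$ is $\cO\oplus\cO(1)$. Fix a geometric point $x$, with equation $t_x\in\BB_1(C)$. The trivial subsheaves of colength one at $x$ form the line $\Aff^1=\BB_1/Ft_x$, and we must show that $H^2_c(\Aff^1,\pi|_N)=0$. Otherwise duality gives a non-zero $N$-equivariant map $v\mapsto h_v$ from $\pi$ to the sections of $\cO^+/t$ on $\BB_1$. After dividing by a constant and changing $t$, we may assume that $\sup_{v,u}|h_v(u)|=1$, where $u$ runs over geometric points.

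We need a Schwarz lemma. Fix $r_0<1$. Then there is $\theta<1$ such that $|h(z)-h(0)|\leq\theta$ for all $|z|\leq r_0$ and all sections $h$ of $\cO^+/t$ on the rigid open unit disc over the untilt. To see this, replace $h$ by a fixed $p$-power, so that it gives a section of $\cO^+/p$. Restrict it to a closed disc of radius between $r_0$ and $1$, and cover that disc by two circles. On a circle with coordinate $Z$, the sections are the $\Z_p(1)$-invariant sums $\sum_{\alpha\in\Z[1/p]}a_\alpha Z^\alpha$. For $\alpha\notin\Z$ the coefficient $a_\alpha$ is killed by $\zeta_p-1$, so it is divisible by $p^{1/2}$. Thus $h$ is a polynomial modulo $p^{1/2}$ on the closed disc, and the estimate follows.

Put $N_m=\varpi^m\cO_F$. Each quotient $\BB_1/N_{m+1}t_x$ is the open unit disc of the Lubin--Tate group, and $N_mt_x$ maps to its $\varpi$-torsion. Applying the estimate to translates of $h_v$ gives
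$$|h_{(n-1)v}(u)|\leq\theta\qquad\text{for all }m\in\Z,\ n\in N_m,\ v\in\pi^{N_{m+1}}\text{ and all }u.$$
These vectors $(n-1)v$ span a non-zero $B$-stable subspace, which must be $\pi$. This contradicts our normalization.
\end{proof}

\begin{pro}\label{pro:extend}
Let $x:S\to X$, and let $\cG\in\cD^{\leq0}(\Bun\times S)$ be supported on bundles of degree one. Then restriction to the semistable locus gives a bijection
$$\Hom(j^*T_x^L\cG,\pi)\to\Hom(j^*\cG,x^*\tau).$$
For $S=X$, every map $j^*\cG\to\tau$ extends uniquely to a map $\cG\to Tj_*\pi$.
\end{pro}
\begin{proof}
In the $\PP^1$ of bundles containing $\cO^2$ with colength one, the unstable ones form $\PP^1(F)$. Therefore we have a triangle
\begin{equation}\label{equ:boundary}
j^*T_x^Lj_!j^*\cG\to j^*T_x^L\cG\to\Ind_B^G(\cM)[1],\qquad\cM\in\cD^{\leq0}([*/B]\times S).
\end{equation}
The last term has no maps to $\pi$, for degree reasons. Its maps to $\pi[1]$ form the group $\Hom(\Ind_B^GH^0(\cM),\pi)$. This vanishes by Lemma~\ref{lem:noind}, because over a totally disconnected base $\pi\otimes_kR^+/t$ is a direct sum of copies of $\pi$. The first assertion now follows by adjunction. The second follows because $j_*$ commutes with pullback along the smooth map $X\to*$.
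\end{proof}

\subsection{A Cayley--Hamilton identity}
\begin{pro}\label{pro:CH}
The group $\SL_1(D)$ acts non-trivially on $\tau$, and $G_F$ acts through a finite quotient. There is a unique semisimple two-dimensional representation $\rho_\pi$, with determinant $\delta$, such that
$$\gamma+\delta(\gamma)\gamma^{-1}=\tr\rho_\pi(\gamma)\in k\quad\text{on }\tau,\qquad\gamma\in G_F.$$
The irreducible $G_F$-subquotients of $\tau\otimes\overline{k}$ are the constituents of $\rho_\pi$.
\end{pro}
\begin{proof}
Work first at a geometric point $x$. By Lemma~\ref{lem:split} for $\dd=2x$, the counit $j^*T_x^LT_xj_!\pi\to\pi$ is a split surjection. By~\eqref{equ:boundary}, $\pi\otimes\Lambda$ is then a quotient of $H^1_c(\Omega,\tau)$, where $\Omega=\PP^1\setminus\PP^1(F)$. If $\SL_1(D)$ acted trivially, the sheaf $\tau$ would extend to a constant sheaf on $\PP^1$. Then $H^1_c(\Omega,\tau)$ would be a quotient of $H^0(\PP^1(F),\tau)$, contrary to Lemma~\ref{lem:noind}. In particular $\tau\neq0$.

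Let $\widehat X$ be the limit of the covers $X'$, and put $\mathcal{E}=\End_{D^\times}(\tau\otimes\Lambda)$. By Lemma~\ref{lem:liouville}(2) and passage to the limit, $\mathcal{E}$ is the group of endomorphisms of $\tau$ over $\widehat X^2$, and also over its diagonal. By Lemma~\ref{lem:exact} we may apply Proposition~\ref{pro:extend} to $T_xj_!\pi$ over $\widehat X^2$. We get
$$\mathcal{E}=\Hom(j^*T_yT_xj_!\pi,\pi^{(2)}),$$
where $\pi^{(2)}$ denotes $\pi$ placed on the component of degree $2$. The natural action of $(\gamma_1,\gamma_2)\in G_F^2$ on the right becomes $f\mapsto\delta(\gamma_2)^{-1}\gamma_2f\gamma_1^{-1}$ on the left.

Exchanging $x$ with $y$ and composing with $s$ defines a linear map $\sigma:\mathcal{E}\to\mathcal{E}$ that interchanges the two actions of $G_F$. We compute it on the diagonal, where $1\in\mathcal{E}$ corresponds to the counit. Lemma~\ref{lem:swap} gives $\sigma(1)=-1$. It also shows that $s-1$ factors through the second arrow of~\eqref{equ:kernel}. Hence $\sigma(f)-f$ factors through the counit, and it is a scalar by Schur's lemma for $\pi$. Since
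$$\sigma(\delta(\gamma)^{-1}\gamma)=\sigma(1)\gamma^{-1}=-\gamma^{-1},$$
the operator $\gamma+\delta(\gamma)\gamma^{-1}$ is a scalar. It preserves $\tau$, so the scalar lies in $k$.

Let $\mathcal{R}$ be the image of $k[G_F]$ in $\End(\tau)$. We have shown that $f^*=-\sigma(f)$ is an anti-involution of $\mathcal{R}$ with $f+f^*\in k$. Hence $fg+gf\in k+kf+kg$, so finitely generated subalgebras of $\mathcal{R}$ are finite. As $G_F$ is topologically finitely generated and acts smoothly, $\mathcal{R}$ is finite. Finally, $f\mapsto ff^*$ is a Cayley--Hamilton determinant of dimension two on $\mathcal{R}$. By~\cite[\S2]{Che} it comes from a unique semisimple representation, whose constituents are the simple $\mathcal{R}\otimes\overline k$-modules.
\end{proof}

Fix a finite quotient $\Gamma=\mathrm{Gal}(F'/F)$ through which $G_F$ acts on $\tau$, and let $X'\to X$ be the corresponding cover. Enlarge $k$ so that it splits $\Gamma$ and $\Gamma\wr S_d$.

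\section{Whittaker sheaves}
\subsection{Whittaker coefficients}
Let $E_0=\cO\oplus\cO(d)$, and fix a non-zero $b_0\in\BB(C)$. The group $\BB$ acts on $E_0$ by unipotent automorphisms, so $n\mapsto nb_0$ defines a map $[*/N]\to\Bun$. For $\cG\in\cD(\Bun\times S)$ put
$$c(\cG)=R\Gamma_c([*/N],\cG\otimes\psi_{b_0}^{-1})[2d]\in\cD(S).$$
This functor commutes with base change in $S$. Let $\add:X^d\to\Div^d$ be the sum map.

\begin{lem}\label{lem:coeff}
\begin{enumerate}
\item On $X^d$ we have $c(H_{x_d}\cdots H_{x_1}j_!\pi)\simeq\add^*W$. At a geometric point with divisor $\dd$, the natural map from $c(H_\dd j_!\pi)$ to this complex is an isomorphism.
\item If $\dd$ is a divisor of degree $d$ over a geometric point and $j^*\cF=0$, then $c(H_\dd\cF)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
A subsheaf $E'\subset E_0$ in $\Gr_\dd$ is trivial if and only if it surjects onto the summand $\cO$. In that case $E_0/E'$ is cyclic, so it has a unique flag of the required type. Moreover $E'$ locally has a basis $(0,b),(1,u)$, where $b$ has divisor $\dd$ and $u\in\BB$. As $\dd$ varies, these subsheaves thus form the stack $[((\BB\setminus0)\times\BB)/P]$, with $P$ acting by $(b,u)\mapsto(ab,u+nb)$. The group $N$ in the definition of $c$ translates $u$ by $Fb_0$. On the quotient by both groups, the function $\Psi(u)$ identifies $\psi_{b_0}^{-1}$ with $\psi$. Forgetting $u$ is a torsor under $\BB/Fb_0$, an iterated extension of $d$ affine lines, and contributes only a shift by $-2d$. What remains is the definition of $W$. This proves (1).

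For (2), filter the locus of non-trivial $E'$ by unions of the closed sets $\{E'\subseteq\cO(-y)\oplus\cO(d)\}$, for $y$ in the support of $\dd$. The stratum attached to $y$ is stable under the larger unipotent group $\BB'$ of sections of $\cO(d)(y)$. It therefore suffices to prove
$$R\Gamma_c([*/N],h^*V\otimes\psi_{b_0}^{-1})=0$$
for $h:[*/N]\to[*/\BB']$ and every $V\in\cD([*/\BB'])$.

The fibre $\BB'/Fb_0$ of $h$ is an iterated extension of affine lines. Pull the above complex back along the first projection of $[*/N]\times_{[*/\BB']}[*/N]$. This changes its compactly supported cohomology only by a shift. Pushing forward along the second projection gives $h^*(V\otimes h_!\psi_{b_0}^{-1})$. So it is enough to show that $h_!\psi_{b_0}^{-1}=0$. Equivalently, we need $R\Gamma_c(\Aff^1,\cL)=0$, where $\Aff^1=\BB'/\BB$ and $\cL$ is defined by the character $\Psi^{-1}$ of $\BB$.

Choose non-zero $t_y,t'\in\BB_1(C)$, vanishing at $y$ and at a different point, and a non-zero $e\in\BB_{d-1}(C)$. Multiplication by $t'/t_y$ defines a map $\BB/Ft_ye\to\BB'/\BB$, which is an iterated $\Aff^1$-torsor. The pullback of $\cL$ is defined by the character $\psi_{t'e}^{-1}$. By Lemma~\ref{lem:fourier}(1), its cohomology is, up to shift, that of $[*/N]$ with coefficients in $C_c(F,\Lambda)$. Here $N$ acts at the point $m\in F$ by $\psi^{-1}_{(t'\pm mt_y)e}$. All these characters are non-trivial, so the cohomology vanishes by Lemma~\ref{lem:fourier}(2).
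\end{proof}

Put $W'=c(H_{x_d}\cdots H_{x_1}j_*\pi)\in\cD(X^d)$. The map $j_!\pi\to j_*\pi$ induces $\iota:\add^*W\to W'$. Let $Y_n\subset X^n$ be the locus of distinct points.

\begin{lem}\label{lem:iota}
The map $\iota$ is an isomorphism over $Y_d$, and it is injective on cohomology sheaves everywhere. Fix distinct $x_3,\dots,x_d\in X(C)$. Along the curve $y\mapsto(y,y,x_3,\dots,x_d)$, each cohomology sheaf of the cone of $\iota$ has the form $\delta\otimes M$ for a $\Lambda$-module $M$.
\end{lem}
\begin{proof}
Let $\cF=i_*i^*j_*\pi$ be the cone of $j_!\pi\to j_*\pi$. At a geometric point, Lemma~\ref{lem:coeff} identifies $\iota$ with the map
$$c(H_\dd j_*\pi)\to c(H_{x_d}\cdots H_{x_1}j_*\pi).$$
This is an isomorphism if the points are distinct, and it is always split injective by Lemma~\ref{lem:split}.

Along the curve, apply~\eqref{equ:kernel} to $H_yH_y\cF$. The first term contributes nothing, by Lemma~\ref{lem:coeff}(2). So the cone of $\iota$ is $c(H_{x_d}\cdots H_{x_3}Z_y\cF)[-2]$. Up to the Tate twist, this is pulled back from $[*/F^\times]$. Scalars act on $\cF$ by $\zeta$, by functoriality, and the last assertion follows.
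\end{proof}

\subsection{Monodromy}\label{sec:monodromy}
A $\Lambda$-module $M$ with an action of $\Gamma\wr S_d$ defines an $S_d$-equivariant sheaf $\cL_M$ on $X^d$. Its \emph{Laumon sheaf} is $L(M)=(\add_*\cL_M)^{S_d}$. For a $k$-representation $A$ we put $L(A)=L(A\otimes\Lambda)$. Let $s_{12}\in S_d$ be the transposition $(1\,2)$, and let $\Gamma_{12}$ be the diagonal copy of $\Gamma$ in the first two factors.

\begin{pro}\label{pro:monodromy}
For each $m$ there are a $\Lambda[\Gamma\wr S_d]$-module $M^m$ and a map $H^m(W)\to L(M^m)$ that is an isomorphism over the multiplicity-free divisors. They have the following properties.
\begin{enumerate}
\item If $M^m=0$, then $H^m(W)=0$.
\item The annihilator of $\tau$ in $k[\Gamma]$ kills $M^m$, for each of the $d$ actions of $\Gamma$.
\item The group $\Gamma_{12}$ acts on $(1-s_{12})M^m$ by $\delta$.
\end{enumerate}
\end{pro}
\begin{proof}
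\emph{A factorization.} The map $f:X\to[*/\Gamma]$ is proper and cohomologically smooth, and $\tau$ is a pullback along it. Put $\cG=f_\natural Tj_!\pi$. By Lemma~\ref{lem:exact} it lies in $\cD^{\leq0}$, and the counit gives a map $j^*f^*\cG\to\tau$. Proposition~\ref{pro:extend} extends this map over $\Bun\times X$. Together with the unit, we obtain
\begin{equation}\label{equ:factor}
Tj_!\pi\xrightarrow{\ \alpha\ }f^*\cG\xrightarrow{\ \beta\ }Tj_*\pi.
\end{equation}
The composite is the identity on the semistable locus. By uniqueness it is the natural map.

Apply $c\circ H_{x_d}\cdots H_{x_2}[-1]$ and take $H^m$. We get maps of sheaves on $X^d$,
$$\cV=\add^*H^m(W)\xrightarrow{\ \alpha\ }\cM\xrightarrow{\ \beta\ }\cV'=H^m(W'),$$
in which $\beta\alpha=\iota$ and $\cM$ is pulled back from $[*/\Gamma]\times X^{d-1}$. By Lemma~\ref{lem:iota}, the map $\alpha$ is injective, and it is split over $Y_d$.

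\emph{Construction of $M^m$.} Let $Y_n'$ be the preimage of $Y_n$ in $X'^n$. On $Y_d'$, the sheaf $\cV$ is a direct summand of a pullback along the map $Y_d'\to Y_{d-1}'$ that forgets $x_1$. By Lemma~\ref{lem:liouville}(2), it is itself the pullback of a sheaf $\cV_1$. By symmetry, $\cV$ also descends along the map that forgets any other $x_r$. The descent datum for $x_r$ and its cocycle condition live on fibre products. On these, forgetting $x_1$ is again a map of the kind in Lemma~\ref{lem:liouville}. So $\cV_1$ inherits a descent datum in each remaining variable. By induction $\cV$ is constant on $Y_d'$, with some value $M=M^m$. Full faithfulness gives the action of $\Gamma\wr S_d$ on $M$.

By Lemma~\ref{lem:liouville}(1), the isomorphism over $Y_d$ extends uniquely to a map $\kappa:\cV\to\cL_M$ on $X^d$. It is $S_d$-equivariant, so it gives a map $H^m(W)\to L(M)$.

\emph{Proof of (1).} Suppose that $M=0$. We show that the stalk of $H^m(W)$ at $\dd$ vanishes, by descending induction on the number of distinct points of $\dd$. Write $\dd=y+\dd'$, with $y$ a multiple point. On the curve $x\mapsto x+\dd'$, the sheaf $\cV$ vanishes outside the support of $\dd'$, by the induction hypothesis. Lemma~\ref{lem:liouville}(1) shows that $\alpha$ is zero on this curve. Since $\alpha$ is injective, $\cV$ vanishes on the whole curve.

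\emph{Proof of (2).} Over $X'$, the complex $f^*\cG$ is the pullback of a complex on $\Bun$ with an action of $\Gamma$. For $a\in k[\Gamma]$, the composite $\beta a\alpha$ formed from~\eqref{equ:factor} restricts to the action of $a$ on $\tau$. If $a$ kills $\tau$, then $\beta a\alpha=0$ by Proposition~\ref{pro:extend}. On $Y_d'$, the map $\alpha:M\to\cM$ is the pullback of a $\Gamma$-equivariant map on $Y_{d-1}'$. Hence $\iota a=\beta a\alpha=0$ there, and $a$ kills $M$.

\emph{Proof of (3).} Work on $X\times Y_{d-1}$. By Lemma~\ref{lem:liouville}(1), the map $\alpha\kappa^{-1}$ on $Y_d$ extends to $\alpha':\cL_M\to\cM$, and $\alpha'\kappa=\alpha$. The kernel of $\beta\alpha'$ is a subsheaf of $\cL_M$ that vanishes on $Y_d$, so it is zero by the same lemma. Thus
$$\cV\subseteq\cL_M\subseteq\cV'.$$
Restrict to the curve of Lemma~\ref{lem:iota}, with $y\neq x_3,\dots,x_d$. There $\cL_M/\cV$ embeds in a sheaf $\delta\otimes M'$. By Lemma~\ref{lem:liouville}(2), the map $\cL_M\to\delta\otimes M'$ comes from a $\Gamma_{12}$-map $M\to\delta\otimes M'$. Its kernel $M_0$ defines the restriction of $\cV$ to the curve. But $s_{12}$ acts trivially on this restriction, since $\cV$ is pulled back from $\Div^d$. Hence $(1-s_{12})M$ is a quotient of $M/M_0$, on which $\Gamma_{12}$ acts by $\delta$.
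\end{proof}

\begin{dfn}\label{def:list}
For a semisimple two-dimensional $\rho$, let $\mathcal{A}(\rho)$ be the following set of representations of $G_F\wr S_d$.
\begin{enumerate}
\item If $\rho$ is irreducible, it consists of $\rho^{\otimes d}$, with $S_d$ permuting the factors.
\item If $\rho=\chi_1\oplus\chi_2$ with $\chi_1\neq\chi_2$, it consists of the inductions of $\chi_1^{\otimes r}\boxtimes\chi_2^{\otimes(d-r)}$ from $G_F\wr(S_r\times S_{d-r})$, for $0<r<d$.
\item If $\rho=\chi\oplus\chi$, it consists of the $\chi^{\otimes d}\otimes S$, where $S$ is a non-trivial irreducible representation of $S_d$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:list}
Let $A$ be an irreducible $k[\Gamma\wr S_d]$-module with properties (2) and (3) of Proposition~\ref{pro:monodromy}. Then either $A\in\mathcal{A}(\rho_\pi)$, or $A=\chi^{\otimes d}$ for a character $\chi$.
\end{lem}
\begin{proof}
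By Clifford theory, $A$ is induced from $\boxtimes_r(\rho_r^{\otimes d_r}\otimes S^{(r)})$. Here the $\rho_r$ are distinct irreducible representations of $\Gamma$, and $S^{(r)}$ is an irreducible representation of $S_{d_r}$. By (2), the $\rho_r$ are constituents of $\rho_\pi$. If $S^{(r)}$ is non-trivial, then a transposition has the eigenvalue $-1$ on it. By (3), $\Gamma$ then acts on $\mathrm{Sym}^2\rho_r$ by the scalar $\delta=\det\rho_\pi$. This forces $\rho_r$ to be a character with square $\delta$, so that $\rho_\pi$ is scalar.
\end{proof}

\subsection{Irreducible supersingular representations}
For a finite-dimensional $k[\Gamma\wr S_d]$-module $A$, extend $L(A)$ by zero to $[\BB/F^\times]$, and let $K_A$ be its inverse Fourier transform. Put $\Pi(A)=H^0(K_A)$. This is a smooth representation of $P$ on the module $H^d_c(\BB\setminus0,L(A))$.

\begin{lem}\label{lem:laumon}
The cohomology of $K_A$ is $N$-trivial in negative degrees.
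\end{lem}
\begin{proof}
Let $U=(\BB_1\setminus0)\times_XX'$. It is the base change to $C$ of $\mathrm{Spd}(F_\infty\otimes_FF')$, where $F_\infty$ is the completed Lubin--Tate extension. By tilting, $U$ is a finite union of punctured perfectoid discs, on which $\varpi$ acts by the $q$-Frobenius. Let $\overline U$ be the union of the full discs. The map to $\BB_1$ extends to $\overline U$ and sends the centres to $0$.

Let $\Delta$ be the kernel of the product map $(F^\times\times\Gamma)\wr S_d\to F^\times$, and let $Q=\Delta\cap(\varpi^\Z)^d$. Then $\Delta/Q$ is compact, and multiplication defines a proper map $\mu:U^d/Q\to\BB\setminus0$. Its geometric fibres are orbits of $\Delta/Q$. The stabilizers embed in $S_d$, so they have order prime to $p$. Therefore
$$L(A)=R\Gamma(\Delta/Q,\mu_*\one\otimes A)\quad\text{on }\BB\setminus0.$$
By the resulting spectral sequence, it suffices to show that $H^m_c(U^d/Q,\psi^{-1})$ is $N$-trivial for $m<d$.

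This cohomology is the derived $Q$-coinvariants of $R\Gamma_c(U^d,\psi^{-1})$. As $\overline U^d\setminus U^d$ maps to $0$, we may replace $U$ by $\overline U$ at the cost of $N$-trivial terms. As in the proof of Lemma~\ref{lem:fourier}, the complex $R\Gamma_c(\overline U^d,\one)$ lies in degree $d$. It has a basis of monomials $Z_1^{\alpha_1}\cdots Z_d^{\alpha_d}$ on the components, with all $\alpha_r<0$. The group $Q$ permutes this basis freely, so there is no higher homology.
\end{proof}

Say that $\pi$ has \emph{type $A$} if there is a map $W\to L(A)$ whose effect on $H^0$, over the multiplicity-free divisors, is given by a non-zero equivariant map $M^0\to A\otimes\Lambda$.

\begin{thm}\label{thm:main}
The representation $\pi$ has type $A$ for some $A\in\mathcal{A}(\rho_\pi)$, and $\pi|_P$ is then a subquotient of $\Pi(A)$. Two members of $\mathcal{S}(\rho)$ that have a common type $A\in\mathcal{A}(\rho)$ are isomorphic.
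\end{thm}
\begin{proof}
Let $m\geq0$ be maximal with $H^m(W)\neq0$. By Proposition~\ref{pro:monodromy}(1), $M^m\neq0$. So $M^m$ has a quotient $A\otimes M$, with $A$ irreducible and $M$ a non-zero $\Lambda$-module. Lemma~\ref{lem:list} applies to $A$. A non-zero map $M\to\Lambda$ gives a non-zero composite
\begin{equation}\label{equ:type}
W\to H^m(W)[-m]\to L(A)[-m].
\end{equation}

Let $K$ be the inverse Fourier transform of the extension of $W$ by zero. By Lemma~\ref{lem:fourier}(3), the cone of $K\to\pi\otimes\Lambda$ has $N$-trivial cohomology. By this and Lemma~\ref{lem:laumon}, the functor $w$ takes
$$K^{\leq0}\to K\to K_A[-m]\to K_A^{\geq0}[-m]$$
back to~\eqref{equ:type}, where the superscripts denote truncations. In particular this composite is non-zero. Hence $m=0$, so $\pi$ has type $A$.

For any map $W\to L(A)$ as in the definition of type, the corresponding composite factors through the image $I$ of $H^0(K)\to\Pi(A)$. Modulo $N$-trivial representations, $I$ is a non-zero quotient of $\pi\otimes\Lambda$. So $\pi|_P$ is a subquotient of $\Pi(A)$.

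Suppose that $A=\chi^{\otimes d}$. By Lubin--Tate theory, $L(A)$ is then pulled back from a character of $F^\times$. By Lemma~\ref{lem:fourier}(1), $\Pi(A)$ is a twist of $C_c(F,\Lambda)$, up to $N$-trivial terms. Thus $\pi|_B$ is the irreducible subrepresentation $C_c(F,k)$ of a principal series. By~\cite{Pas} the embedding is $G$-equivariant, which is impossible for supersingular $\pi$. Hence $A\in\mathcal{A}(\rho_\pi)$.

Now let $\pi,\pi'\in\mathcal{S}(\rho)$ both have type $A$. Choose common $k$ and $\Gamma$, and let $I,I'\subseteq\Pi(A)$ be as above. If $\pi|_P\not\simeq\pi'|_P$, then $I\cap I'$ is $N$-trivial. The functor $w^0=H^0\circ w$ is left exact on representations and kills the $N$-trivial ones. Moreover $w^0(\Pi(A))=H^0(w(K_A^{\geq0}))=L(A)$. Therefore
$$w^0(I)\cap w^0(I')=0\quad\text{in }L(A).$$
But $w^0(I)$ contains the image of $H^0(W)$. Since $A$ is absolutely irreducible, that image is generically $A\otimes J$ for a non-zero ideal $J$ of $\Lambda$. Likewise $w^0(I')$ generically contains $A\otimes J'$ with $J'\neq0$. The ideals of $\Lambda$ are totally ordered, so $J\cap J'\neq0$, a contradiction.

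Thus $\pi|_P\simeq\pi'|_P$. The central characters agree, being determined by $\det\rho$. Hence $\pi\simeq\pi'$.
\end{proof}

Theorem~\ref{thm:main} gives $|\mathcal{S}(\rho)|\leq|\mathcal{A}(\rho)|$, which proves all the upper bounds in Theorem~\ref{thm:intro}. Corollary~\ref{cor:finite} follows as well. Indeed, if $\pi$ is defined over $k$, then $\tr\rho_\pi$ takes values in $k$, and $G_F$ has only finitely many such semisimple two-dimensional representations.

\subsection{Existence}\label{sec:existence}
It remains to show that $\mathcal{S}(\rho)$ is non-empty for irreducible $\rho$. Here we combine known global results.

\begin{pro}
If $\rho$ is irreducible, then $\rho\simeq\rho_\pi$ for some $\pi\in\mathcal{S}$.
\end{pro}
\begin{proof}
Twisting $\pi$ by a character twists $\rho_\pi$ accordingly, so it suffices to realize some twist of $\rho$. By~\cite[Appendix~A]{GK}, there are a totally real field with a place $v$ of completion $F$, and an irreducible modular mod $p$ Galois representation $r$ of that field, such that $r|_{G_F}$ is a twist of $\rho$. After a quadratic base change split at $v$, the representation $r$ comes from an eigenform of weight two on a totally definite quaternion algebra split at $v$. Let $V$ be the space of $k$-valued forms of fixed level away from $v$ and arbitrary level at $v$, localized at $r$. It is an admissible representation of $G$.

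The eigenspace of our form in completed cohomology is a non-zero admissible unitary Banach representation. Its locally analytic vectors have an infinitesimal character~\cite[\S9]{DPS}. By the main theorem of~\cite{Sor}, its reduction is a holonomic subrepresentation of $V$. After enlarging $k$, we thus find an absolutely irreducible holonomic $\pi\subseteq V$. It is supersingular, since otherwise $r$ would come from a form that is ordinary at $v$, and $\rho$ would be reducible.

By~\cite[\S5 and Theorem~6.2]{Sch}, $\cJ^1(V)$ is the localized first cohomology of a tower of Shimura curves, and its irreducible $G_F$-subquotients are all isomorphic to one twist $\rho'$ of $\rho$. Consider the exact sequence
$$\cJ^0(V/\pi)\to\cJ^1(\pi)\to\cJ^1(V).$$
The group $\SL_1(D)$ acts trivially on the first term~\cite[Proposition~4.7]{Sch}, and non-trivially on the second by Proposition~\ref{pro:CH}. So the second map is non-zero, and $\rho'$ is a subquotient of $\cJ^1(\pi)$. Hence $\rho_\pi\simeq\rho'$.
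\end{proof}

This completes the proof of Theorem~\ref{thm:intro}.

\begin{rem}
Finiteness of $k$ is needed in order to apply Scholze's comparison theorem. The inequality $p>d$ is used to divide by $n$ in Lemma~\ref{lem:split} and to take invariants under $S_d$. Holonomicity enters Theorem~\ref{thm:main} only through Lemma~\ref{lem:noind}. The same upper bounds therefore hold for the class of all absolutely irreducible admissible supersingular representations over finite fields that are not quotients of a representation $\Ind_B^GA$.
\end{rem}

\end{document}
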